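\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[lem]{Definition}
\newtheorem{rem}[lem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\pa}{\partial}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\scal}{\operatorname{scal}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Lie}{\mathcal L}
\newcommand{\K}{\mathcal K}
\newcommand{\F}{\mathcal F}
\newcommand{\E}{\mathcal E}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\D}{\mathbf D}

\title{\Large\sf Bubbling of ALE spaces along immortal and ancient Ricci flows near orbifold solitons}
\author{Claude}
\date{Autonomous unpublished manuscript}

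\begin{document}
\maketitle
\tableofcontents

\begin{abstract}
We construct Ricci flows in dimensions $n\ge4$ which converge at infinite time to an orbifold Ricci soliton, while a prescribed stable and integrable Ricci-flat ALE space bubbles off at each singular point. We obtain
\begin{itemize}
\item immortal flows converging to quotients of the Bryant soliton,
\item ancient and immortal flows for spherical and hyperbolic orbifolds,
\item ancient flows coming out of $(S^2\times\R^2)/\Z_q$.
\end{itemize}
This proves the conjectures of Deruelle and Ozuch on Bryant quotients and on Calabi bubbles, and their conjecture on orbifold cylinders for $S^2\times\R^2$. The size of the bubble is determined by the curvature of the soliton at the singular point. No stability of the soliton is assumed.
\end{abstract}

\section{Introduction}
We study complete solutions of the normalized Ricci flow
\begin{equation}\label{RF}
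\pa_tg=-2\Ric(g)+2\Lambda g,\qquad\Lambda\in\R,
\end{equation}
in dimension $n\ge4$. A solution is \emph{immortal} if it exists for all large $t$, and \emph{ancient} if it exists for all large $-t$. A gradient Ricci soliton
\begin{equation}\label{sol}
\Ric(g_o)+\nabla^2f=\Lambda g_o
\end{equation}
is a stationary solution up to diffeomorphisms.

From dimension four on, the limit of a smooth flow can be a soliton with orbifold points. The expected mechanism is that a Ricci-flat asymptotically locally Euclidean (ALE) space shrinks to each of these points. The basic examples of such spaces are the hyperk\"ahler four-manifolds of Kronheimer \cite{Kr} and the Calabi metrics \cite{Ca}, which are asymptotic to $\C^m/\Z_m$. The earlier constructions closest to ours are the following.
\begin{itemize}
\item Brendle and Kapouleas \cite{BK} glued Eguchi--Hanson spaces into a flat four-dimensional orbifold and obtained an ancient flow.
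\item Appleton \cite{Ap} found $U(2)$-invariant flows with an Eguchi--Hanson singularity at finite time.
\item Deruelle and Ozuch \cite{DO} used hyperk\"ahler bubbles to construct ancient flows from spherical suspensions, and immortal flows converging to compact Einstein orbifolds whose self-dual curvature is negative. Their flows are compact and four-dimensional.
\end{itemize}
The stability of an ALE space by itself is studied in \cite{DK,KP,SW}.

In the section ``Further directions'' of \cite{DO}, Deruelle and Ozuch made the following conjectures.
\begin{enumerate}[(A)]
\item For every finite $\Gamma\subset SU(2)$ and every hyperk\"ahler ALE space with group $\Gamma$, some immortal flow approaches the quotient of the Bryant soliton by $\Gamma$ and bubbles off that space.
\item In each dimension $2m\ge6$, Calabi metrics bubble off along an ancient flow from $S^{2m}/\Z_m$, and along immortal flows for hyperbolic orbifolds with singularities $\R^{2m}/\Z_m$.
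\item There are ancient flows coming out of orbifold cylinders.
\item In dimension four, the spherical and hyperbolic constructions work for every stable Ricci-flat ALE space.
\end{enumerate}
We prove (A), in every dimension and for every stable integrable bubble, and we prove (B). We prove (C) for quotients of $S^2\times\R^2$, and (D) for integrable bubbles. All of these follow from one gluing theorem. Its proof adapts the scheme by which Harada \cite{Ha} controls the scale of a bubble of the six-dimensional Fujita equation through the outer solution.

\section{Main Result}\label{s2}
Throughout, $(M_o,g_o,f)$ is a complete $n$-dimensional orbifold satisfying \eqref{sol}. It has finitely many singular points $p_1,\dots,p_J$, with $J\ge1$. The point $p_j$ is modeled on $\R^n/\Gamma_j$, where $\Gamma_j\subset SO(n)$ is nontrivial and acts freely on $S^{n-1}$. We assume \emph{bounded geometry}: the curvature and all its derivatives are bounded, and the injectivity radius is bounded below outside a neighborhood of the $p_j$.

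Let $(N,b)$ be a Ricci-flat ALE manifold. Let $L_b=\Delta+2\Rm$ be its Lichnerowicz operator on symmetric $2$-tensors, and put $\K=\ker_{L^2}L_b$. As in \cite{DK}, we say that $(N,b)$ is
\begin{itemize}
\item \emph{stable} if $L_b\le0$ on $L^2$;
\item \emph{integrable} if the stationary points near $b$ of the Ricci--DeTurck flow with reference metric $b$ form a smooth manifold with tangent space $\K$.
\end{itemize}
We call $(N,b)$ a \emph{bubble} if it is nonflat and has both properties. Every nonflat Calabi--Yau ALE manifold is a bubble \cite{DK}. This includes the spaces of Kronheimer and of Calabi.

Suppose that a bubble $(N_j,b_j)$ with group $\Gamma_j$ is given at each $p_j$. Let $M$ be obtained from $M_o$ by replacing a neighborhood of each $p_j$ with $N_j$. For $a\ne0$ and small $\lambda_0>0$, put
\[
\lambda(t)=e^{at},\qquad I=\{t\in\R;\ \lambda(t)\le\lambda_0\}.
\]
A flow on $I$ is immortal if $a<0$ and ancient if $a>0$. We say that a smooth complete solution $g(t)$ of \eqref{RF} on $M\times I$ \emph{bubbles at rate $a$} if the following hold as $\lambda(t)\to0$.
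\begin{enumerate}[(c1)]
\item $(M,g(t))$ converges to $(M_o,g_o)$ in the pointed Gromov--Hausdorff sense, and smoothly, up to diffeomorphisms, away from the $p_j$.
\item For each $j$, $(M,\lambda(t)^{-2}g(t))$ converges to $(N_j,b_j)$ in the pointed smooth sense, for suitable base points.
\item $\lambda(t)^2\sup_M|\Rm(g(t))|\to\max_j\max_{N_j}|\Rm(b_j)|$, while $\sup_M|\Ric(g(t))|$ stays bounded.
\end{enumerate}

\begin{thm}[Bryant Quotients]\label{t1}
Let $n\ge4$ and let $(N,b)$ be a bubble with group $\Gamma$. Let $M_o$ be the quotient by $\Gamma$ of the $n$-dimensional Bryant soliton, with scalar curvature $1$ at the tip. Then there is an immortal Ricci flow $(\Lambda=0)$ on $N$ which bubbles at rate
\[
a=-\tfrac1{2(n-1)}.
\]
In particular, its Ricci curvature is bounded and its curvature grows like $e^{t/(n-1)}$.
\end{thm}

\begin{thm}[Space Forms]\label{t2}
Let $n\ge4$, and let $M_o$ have constant curvature $K=\pm1$, so that $\Lambda=(n-1)K$. For any choice of bubbles $(N_j,b_j)$ with groups $\Gamma_j$, there is a solution of \eqref{RF} which bubbles at rate
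\[
a=\tfrac{n-2}2K.
\]
It is ancient if $K=1$ and immortal if $K=-1$.
\end{thm}

With Calabi bubbles, Theorem \ref{t2} applies to $S^{2m}/\Z_m$, to $\mathbb H^{2m}/\Z_m$, and to every compact hyperbolic orbifold whose singularities are $\C^m/\Z_m$.

For the next result, let $S^2$ have curvature $\Lambda>0$. Let the generator of $\Z_q$ rotate $S^2$ by $2\pi/q$ and $\R^2$ by $-2\pi/q$. The quotient of $S^2\times\R^2$ has two singular points, both modeled on $\C^2/\Z_q$ with $\Z_q\subset SU(2)$.

\begin{thm}[Cylinders]\label{t3}
Let $q\ge2$ and $M_o=(S^2\times\R^2)/\Z_q$. At each singular point choose a Ricci-flat ALE K\"ahler metric on the minimal resolution of $\C^2/\Z_q$. Then there is an ancient solution of \eqref{RF} which bubbles at rate $a=\Lambda$.
\end{thm}

The general statement uses a matching condition, given in Definition \ref{match}. It involves the soliton only through $\Lambda$ and its Taylor expansion to second order at the singular point.

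\begin{thm}[Gluing]\label{t4}
Let $n\ge4$. Suppose that each bubble $(N_j,b_j)$ matches $M_o$ at $p_j$ at the same rate $a\ne0$. Assume one of the following:
\begin{enumerate}[\rm(O1)]
\item $f$ is bounded above and $|\nabla f|$ is bounded;
\item $a>0$, and $2g_o(\Rm h,h)\le(\frac n2+1)a|h|^2$ pointwise for all symmetric $2$-tensors $h$.
\end{enumerate}
Then there is a solution of \eqref{RF} which bubbles at rate $a$.
\end{thm}

\begin{rem}
If $\Lambda\ne0$, we can rescale to an unnormalized Ricci flow with time $\tilde t$. Its maximal curvature is comparable to $|\tilde t|^{-1+a/\Lambda}$. In Theorem \ref{t2} this is $|\tilde t|^{-n/(2(n-1))}$, which for $n=4$ is the rate $|\tilde t|^{-2/3}$ found in \cite{DO}. In Theorem \ref{t3} the bubbles have asymptotically constant size.
\end{rem}

\begin{rem}
We do not treat quotients of $S^3\times\R$ in (C), nor nonintegrable ALE spaces in (D). For a compact four-dimensional $M_o$ and hyperk\"ahler bubbles, the existence statement of Theorem \ref{t2} is due to \cite{DO} in the hyperbolic case and for suspensions. That paper also gives families of such flows and finer curvature estimates.
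\end{rem}

\begin{rem}
The rate $a$ is a dynamical form of the obstruction to desingularizing Einstein orbifolds, studied by Biquard \cite{Bi}, Morteza and Viaclovsky \cite{MV} and Ozuch \cite{Oz}. This interpretation is due to \cite{BK,DO}. For hyperk\"ahler bubbles the corresponding ODE was derived in \cite{DO}, where solitons are also discussed.
\end{rem}

We now describe the method. For $u_t=\Delta u+|u|u$ on $\R^6$, Harada \cite{Ha} matches a rescaled ground state and one corrector with a solution $\theta$ of the heat equation. The result is the law $\dot\lambda/\lambda=\frac54\theta(0,t)$. He then chooses the tail of the initial data so that the outer solution has the required behavior at the origin for all large times.

An ALE bubble obeys a law of the same type, with the curvature of the outer metric in place of $\theta(0,t)$. We follow the same order of construction: one corrector, an ODE for the zero modes, an $L^2$ estimate for the inner problem, and a separate outer problem. The inner--outer decomposition goes back to \cite{CDM,DDW}.

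We also use the outer initial data as a free parameter. On the Bryant soliton of Theorem \ref{t1}, the continuous spectrum of the linearized flow reaches $-\frac14$, so a general perturbation decays too slowly for our estimates. In Section \ref{s4} we choose the slow part of the data by the Lyapunov--Perron formula, which produces any prescribed exponential decay. This costs a small power of $\lambda$. Every error term gains a larger power, so no spectral gap is needed.

\section{Preliminary}\label{s3}
\subsection{Notation}
We write the proof for one singular point $p$ with bubble $(N,b)$. For several points the inner construction is made at each of them, and nothing else changes. Fix
\[
\alpha=\tfrac12,\qquad\tau=\tfrac n2+\tfrac54.
\]
The number $\tau$ is not an integer, and $\frac n2+1<\tau<n$. The Euclidean metric is $g_e$. The notation $h=O_\infty(r^{-\sigma})$ means that $|\nabla^lh|\le C_lr^{-\sigma-l}$ for all $l$, and $C^{l,\alpha}_{-\sigma}$ is the corresponding weighted H\"older space.

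By \cite{BKN}, the end of $N$ has a chart $y$ of order $n-1$, and of order $4$ if $n=4$. In both cases
\[
b-g_e=O_\infty(r^{-\tau}).
\]
Any chart with this property may be used. Near $p$ we fix $\Gamma$-equivariant coordinates $x$ in which $g_o=g_e+O(|x|^2)$. After multiplying $b$ and $g_o$ by constants and changing time accordingly, we may assume that these charts cover $\{|y|>1\}$ and $\{|x|<5\}$.

Let $r\ge1$ be a smooth function on $N$ with $r=|y|$ for $|y|\ge2$ and $r\le2$ elsewhere. We use two smooth cut off functions:
\[
\chi=\begin{cases}0&r\le2,\\1&r\ge3,\end{cases}
\qquad
\eta=\begin{cases}1&|x|\le1,\\0&|x|\ge2.\end{cases}
\]
The symbols $\langle\cdot,\cdot\rangle$ and $\|\cdot\|_2$ refer to $L^2(N,b)$. Hardy's inequality $\|h/r\|_2\le C\|\nabla h\|_2$ holds on $N$. With $\beta_b(h)=\operatorname{div}h-\frac12d\tr h$, regarded as a vector field, the linearized Ricci tensor is
\begin{equation}\label{linric}
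-2\Ric'_b(h)=L_bh-\Lie_{\beta_b(h)}b.
\end{equation}
Constants $C$ never depend on $t$ or $\lambda_0$.

\subsection{Linearization around the Bubble}
\begin{lem}\label{decay}
\begin{enumerate}[\rm(i)]
\item If $L_bh=0$ and $h=O_\infty(r^{-\sigma})$ for some $\sigma>0$, then $h$ is trace-free, divergence-free and $O_\infty(r^{-\tau})$. These tensors form $\K$.
\item Let $k_1,\dots,k_d$ be an orthonormal basis of $\K$. There are Ricci-flat metrics $b_\xi$, for small $\xi\in\R^d$, such that $b_0=b$ and $\pa_{\xi_i}b_\xi|_{\xi=0}=k_i$. The map $\xi\mapsto b_\xi-b$ is smooth into $C^{l,\alpha}_{-\tau}$ for every $l$.
\end{enumerate}
\end{lem}
Decay estimates of this kind are proved in \cite{DK,KP}. We derive this form in Section \ref{s91}. The next inequality is the strong positivity used in \cite{DK}.

\begin{lem}\label{coer}
There is $c>0$ such that $-\langle L_bh,h\rangle\ge c\|\nabla h\|_2^2$ for all $h\in H^1$ with $h\perp\K$.
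\end{lem}
\begin{proof}
Let $\dot H^1$ be the completion of $H^1$ for the norm $\|\nabla h\|_2$. Since $rk_i\in L^2$, the functionals $\langle\cdot,k_i\rangle$ are continuous on $\dot H^1$. Since $\Rm=O(r^{-\tau-2})$, the form $\langle\Rm h,h\rangle$ is compact on $\dot H^1$.

Suppose that $h_j\perp\K$, $\|\nabla h_j\|_2=1$ and $\langle L_bh_j,h_j\rangle\to0$. A weak limit $h$ is orthogonal to $\K$ and satisfies $2\langle\Rm h,h\rangle=1\ge\|\nabla h\|_2^2$. By stability, $h$ minimizes the quadratic form of $-L_b$, so $L_bh=0$. As $h/r\in L^2$, elliptic estimates give $h=O_\infty(r^{1-n/2})$. Thus $h\in\K$ and $h=0$, a contradiction.
\end{proof}

\subsection{Interior Bounds for Parabolic Equations}
We use H\"older norms in space only.

\begin{lem}[\cite{Br,Li}]\label{schauder}
Let $u$ be a vector-valued solution of
\[
\pa_tu=a^{ij}\pa_i\pa_ju+A^i\pa_iu+A^0u+F\quad\text{in }B_2\times(-1,0].
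\]
Assume that $a^{ij}$ is scalar and uniformly elliptic, and that all coefficients are bounded in $L^\infty_tC^1_x$. Then
\[
\sup_{-1/2\le t\le0}\|u(t)\|_{C^{2,\alpha}(B_1)}\le C\sup_{-1<t\le0}\bigl(\|u(t)\|_{L^2(B_2)}+\|F(t)\|_{C^\alpha(B_2)}\bigr).
\]
\end{lem}
The references treat scalar equations. The lower order coupling is absorbed by interpolation, and the $L^2$ norm on the right comes from the local maximum estimate. Since $u$ is then Lipschitz in time, interpolation also shows that $\pa u$ and $\pa^2u$ are continuous in space and time. The source $F$ may jump in time, so we may always extend a source by zero outside $I$.

\subsection{Solvability of $L_bT+F=0$}
\begin{lem}\label{ell}
If $F=O_\infty(r^{-\tau})$ and $F\perp\K$, there is $T=O_\infty(r^{2-\tau})$ with $L_bT+F=0$.
\end{lem}
\begin{proof}
We have $0<\tau-2<n-2$. Hence $\Delta:C^{2,\alpha}_{2-\tau}\to C^{0,\alpha}_{-\tau}$ is an isomorphism \cite{Ba,DK}, and its compact perturbation $L_b$ has index zero. The kernel of $L_b$ is $\K$. Its range is orthogonal to $\K$, because the boundary terms in Green's formula are $O(r^{n-2\tau})$. So the range is exactly $\K^\perp$. Elliptic regularity gives the higher derivatives.
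\end{proof}

\section{Fast Decaying Solutions of the Linearized Flow}\label{s4}
\subsection{Choice of Initial Data}
\begin{lem}\label{perron}
Let $A$ be a square matrix, or a self-adjoint operator on a Hilbert space which is bounded above. Let $\gamma,\kappa>0$. There is a linear map $F\mapsto u$ with the following property. If $\|F(t)\|\le\lambda(t)^\gamma$ on $I$ and $F=0$ outside $I$, then $u$ is a mild solution of $\dot u=Au+F$ on $\R$, and
\[
\|u(t)\|\le C\lambda(t)^{\gamma-\kappa}\quad\text{whenever }\operatorname{dist}(t,I)\le1.
\]
\end{lem}
\begin{proof}
Choose $\gamma'\in(\gamma-\kappa,\gamma)$ and put $\mu=a\gamma'$. In the matrix case, choose $\gamma'$ so that $\mu$ is not the real part of an eigenvalue. Let $\Pi_+$ be the spectral projection for $\{\operatorname{Re}z>\mu\}$, and let $\Pi_-=1-\Pi_+$. The operator $A\Pi_+$ is bounded, and
\[
\|e^{sA}\Pi_-\|\le Ce^{\mu s}\quad(s\ge0),\qquad\|e^{sA}\Pi_+\|\le Ce^{\mu s}\quad(s\le0).
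\]
Define
\[
u(t)=\int_{-\infty}^te^{(t-t')A}\Pi_-F(t')\,dt'-\int_t^\infty e^{(t-t')A}\Pi_+F(t')\,dt'.
\]
Then $\|u(t)\|\le C\lambda(t)^{\gamma'}\int_I\lambda(t')^{\gamma-\gamma'}dt'\le C\lambda(t)^{\gamma'}$.
\end{proof}

\subsection{The Linearized Flow on the Orbifold}
Let $\Delta_L$ be the Lichnerowicz Laplacian of $g_o$. By \eqref{sol},
\[
L_o:=\Delta_L+2\Lambda-\Lie_{\nabla f}=\Delta-\nabla_{\nabla f}+2\Rm.
\]
This operator is self-adjoint and bounded above on $L^2(M_o,e^{-f})$. We write
\[
\|u\|_*=\|u\|_{L^2(e^{-f})}\ \text{ under (O1)},\qquad\|u\|_*=0\ \text{ under (O2)}.
\]
If both conditions hold, we use (O1). H\"older norms near $p$ are taken on the local cover.

\begin{lem}\label{outer}
Let $\gamma>\frac n2+1$ and $\kappa>0$. There is a linear map $F\mapsto u$, with $\pa_tu-L_ou=F$ on $M_o\times I$, with the following property. If $F$ is continuous and $\|F(t)\|_{C^\alpha}+\|F(t)\|_*\le\lambda^\gamma$ on $I$, then
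\[
\|u(t)\|_{C^{2,\alpha}}+\|u(t)\|_*\le C\lambda^{\gamma-\kappa}\quad\text{on }I.
\]
\end{lem}
\begin{proof}
Under (O1), Lemma \ref{perron} with $A=L_o$ gives $u$ and the bound for $\|u\|_*$. Since $e^{-f}$ is bounded below, this also bounds the $L^2$ norm on every unit ball. The coefficients of $L_o$ are bounded with their derivatives, so Lemma \ref{schauder} applies uniformly.

Under (O2), let $\varphi_s$ be the flow of $\nabla f$. It is complete because $\nabla^2f$ is bounded. Pulling back by $\varphi_{t-t_0}$ removes the term $\Lie_{\nabla f}$. It replaces $g_o$ by $\varphi_{t-t_0}^*g_o$, which for $|t-t_0|\le1$ is uniformly equivalent to $g_o$, with bounded derivatives. Therefore the Cauchy problem has a unique bounded solution, the maximum principle holds, and Lemma \ref{schauder} applies uniformly. By (O2), the solution operator satisfies $\|e^{sL_o}\|_{L^\infty\to L^\infty}\le e^{(n/2+1)as}$. Hence
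\[
u(t)=\int_{-\infty}^te^{(t-t')L_o}F(t')\,dt'
\]
converges and is bounded by $C\lambda^\gamma$. Lemma \ref{schauder} gives the $C^{2,\alpha}$ bound.
\end{proof}

\section{Speed of the Bubble}\label{s5}
\subsection{Outer Region: $|x|\sim1$}
Here the flow is close to $g_o$. Since $\Gamma$ fixes no nonzero vector, $\nabla f(p)=0$. Thus
\[
\theta:=g_o-g_e=P(x)+O(|x|^3),\qquad\nabla f=Bx+O(|x|^2),
\]
where $P$ is a tensor with homogeneous quadratic coefficients and $B=\nabla^2f(p)$. At $p$, equation \eqref{sol} reads
\begin{equation}\label{jet}
\Ric'_{g_e}(P)+B=\Lambda g_e.
\end{equation}

\subsection{Inner Region: $|x|\sim\lambda(t)$}
Put $x=\lambda y$ and $g=\lambda^2\hat g$. In the coordinates $y$, the equation $\pa_tg=-2\Ric(g)+2\Lambda g-\Lie_{\nabla f}g$ becomes
\[
\lambda^2\pa_t\hat g=-2\Ric(\hat g)+\lambda^2\bigl(2(\Lambda-a)\hat g+\Lie_{ay-\nabla f}\,\hat g\bigr).
\]
We extend the vector field to $N$ by multiplying it by $\chi$, and we try $\hat g=b+\lambda^2(\chi P+T)$. Up to a Lie derivative, the terms of order $\lambda^2$ give $L_bT+F_*=0$, where
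\begin{equation}\label{Fstar}
F_*=-2\Ric'_b(\chi P)+2(\Lambda-a)b+\Lie_{\chi(a-B)y}\,b.
\end{equation}
By \eqref{jet}, $F_*=O_\infty(r^{-\tau})$.

\subsection{Matching Conditions}
\begin{dfn}\label{match}
The bubble \emph{matches $M_o$ at rate $a$} if $F_*\perp\K$ for some choice of the charts $x$ and $y$.
\end{dfn}

\begin{lem}\label{const}
Suppose that all sectional curvatures of $g_o$ at $p$ equal $K$. Then every bubble with group $\Gamma$ matches at the rate
\begin{equation}\label{law}
a=\Lambda-\tfrac n2K=\Lambda-\tfrac{\scal(p)}{2(n-1)}.
\end{equation}
\end{lem}
\begin{proof}
In normal coordinates,
\[
P=\tfrac K3(y\otimes y-|y|^2g_e),\quad\beta_{g_e}(P)=\tfrac{2K}3(n-1)y,\quad B=\Lambda-(n-1)K.
\]
Let $k\in\K$, and define
\[
\mathsf m(\varrho)=\varrho^n\int_{S^{n-1}/\Gamma}k(\pa_r,\pa_r)(\varrho\omega)\,d\omega.
\]
In the boundary terms below we replace $b$ by $g_e$ and discard $\tr_{g_e}k$. The resulting errors are $O(\varrho^{n-2\tau})=o(1)$. Since $k$ is divergence-free,
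\[
\int_{r<\varrho}b(\Lie_{\chi y}b,k)=2\mathsf m(\varrho)+o(1).
\]
The left side converges, because $\Lie_{\chi y}b-2b=O(r^{-\tau})$ and $\tr k=0$. So $\mathsf m(\varrho)$ converges. Green's formula gives
\[
\int_{r<\varrho}b(L_b(\chi P),k)=\int_{r=\varrho}\bigl(\pa_rP\cdot k-P\cdot\pa_rk\bigr)+o(1)=\tfrac K3\bigl((n+2)\mathsf m-\varrho\mathsf m'\bigr)+o(1).
\]
Using \eqref{linric} and \eqref{Fstar}, we find
\begin{align*}
\int_{r<\varrho}b(F_*,k)&=\Bigl(\tfrac K3(n+2)-\tfrac{4K}3(n-1)+2(a-\Lambda)+2(n-1)K\Bigr)\mathsf m-\tfrac K3\varrho\mathsf m'+o(1)\\
&=\bigl(nK+2(a-\Lambda)\bigr)\mathsf m-\tfrac K3\varrho\mathsf m'+o(1).
\end{align*}
As $\mathsf m$ converges, $\varrho\mathsf m'(\varrho)\to0$ along some sequence $\varrho\to\infty$. Hence \eqref{law} gives $\langle F_*,k\rangle=0$.
\end{proof}

\begin{lem}\label{kahler}
The bubbles in Theorem \ref{t3} match at the rate $a=\Lambda$.
\end{lem}
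\begin{proof}
Reflection in the equator exchanges the two singular points, so it suffices to treat one. Let $z_1$ be a stereographic coordinate on $S^2$ centered at the pole, and let $z_2$ be the coordinate on $\R^2=\C$. Then $f=\frac\Lambda2|z_2|^2$, and $P$ is the Hermitian tensor of the form $i\pa\bar\pa\Phi$, with $\Phi$ a constant multiple of $|z_1|^4$. On $N$ we use the holomorphic chart given by the resolution. In it, $b-g_e=O_\infty(r^{-4})$ \cite[Theorem 8.2.3]{Jo}. Let $\omega_b$ be the K\"ahler form.

For $a=\Lambda$, the field $(a-B)y$ generates the dilations of $z_1$. The resolution is toric, so this field extends to a real holomorphic vector field $Z$ on $N$. In \eqref{Fstar} we replace $\chi(a-B)y$ by $Z$, and $\chi P$ by the Hermitian tensor of $i\pa\bar\pa(\chi\Phi)$. Both changes are compactly supported. By \eqref{linric} and Lemma \ref{decay}, they do not affect $\langle F_*,k\rangle$ for $k\in\K$.

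The modified $F_*$ is Hermitian. Its $(1,1)$-form $\varsigma$ is exact, since the variation of the Ricci form is exact and $\Lie_Z\omega_b=d\iota_Z\omega_b$. Also $\varsigma=O_\infty(r^{-\tau})$. Integrating radially from infinity gives a primitive of size $O(r^{1-\tau})$ on the end. Since $H^1(S^3/\Z_q;\R)=0$, the form $\varsigma$ has a global primitive with this decay.

The Hermitian part of $k\in\K$ corresponds to an $L^2$ harmonic $(1,1)$-form \cite[Chapter 12]{Be}. This form is coclosed and $O(r^{-\tau})$. By Stokes' theorem it is orthogonal to $\varsigma$. The anti-Hermitian part of $k$ is pointwise orthogonal to the modified $F_*$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{t1}--\ref{t3}, given Theorem \ref{t4}]
The Bryant soliton is rotationally symmetric, has positive curvature and has bounded geometry \cite[Chapter 1]{Ch}. Its potential is concave, with its maximum at the tip, and $\scal+|\nabla f|^2=1$. Thus its quotients satisfy (O1), and Lemma \ref{const} gives Theorem \ref{t1}. For space forms we have $f=0$, and Lemma \ref{const} gives Theorem \ref{t2}.

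On $S^2\times\R^2$ the largest eigenvalue of $2\Rm$ on symmetric tensors is $2\Lambda$. Since $2\Lambda<3a$ for $a=\Lambda$, condition (O2) holds. Lemma \ref{kahler} gives Theorem \ref{t3}.
\end{proof}

\section{Analytical Formulation of the Problem}\label{s6}
From now on we assume the hypotheses of Theorem \ref{t4}. Let $T$ be the solution of $L_bT+F_*=0$ given by Lemma \ref{ell}, and put $Y=\beta_b(T)=O_\infty(r^{1-\tau})$.

\subsection{Setting}
Let $M_t$ be the manifold obtained by gluing the inner chart $\{r<4/\lambda\}\subset N$ to $M_o\setminus\{|x|\le2\lambda\}$ by $x=\lambda y$. The union of the $M_t$ is a smooth bundle over $I$ with fiber $M$. The functions $\chi$ and $\eta$ extend to it by constants. On the overlap, $\pa_t|_y=\pa_t|_x+ax\cdot\pa_x$.

Define a vector field $\D$ with $dt(\D)=1$ by
\[
\D=\pa_t|_y-X,\qquad X=\chi\,(ay-\nabla f)+\eta Y
\]
in the inner chart, and by $\D=\pa_t|_x+\nabla f$ elsewhere. The two definitions agree where $|x|\ge2$.

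Let $\xi(t)\in\R^d$ be a small $C^1$ function, and let $\theta_\lambda=\theta_{ij}(\lambda y)\,dy^idy^j$. Our approximate solution is $\bar g_\xi=\lambda^2\hat g_\xi$ in the inner chart, where
\begin{equation}\label{ansatz}
\hat g_\xi=\eta\,(b_\xi+\lambda^2T)+(1-\eta)g_e+\chi\theta_\lambda.
\end{equation}
It equals $g_o$ for $|x|\ge2$, and we extend it by $g_o$. For small $\lambda_0$ it is a metric, and $\hat g_\xi$ is uniformly equivalent to $b$.

We look for $g=\bar g_\xi+\psi$ satisfying
\begin{equation}\label{RDT}
\Lie_\D g=-2\Ric(g)+2\Lambda g+\Lie_Wg,\qquad W^l=g^{ij}\bigl(\Gamma(g)-\Gamma(\bar g_\xi)\bigr)^l_{ij}.
\end{equation}
Pulling back such a $g$ by the flow of $\D-W$ gives a solution of \eqref{RF} on a fixed manifold. By \cite[Lemma 2.1]{Sh}, equation \eqref{RDT} is equivalent to
\begin{equation}\label{psi}
\Lie_\D\psi-\Delta_{L,\bar g_\xi}\psi-2\Lambda\psi=\E(\xi)+\mathcal N_\xi(\psi),
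\end{equation}
where
\begin{align*}
\E(\xi)&=-2\Ric(\bar g_\xi)+2\Lambda\bar g_\xi-\Lie_\D\bar g_\xi,\\
\mathcal N_\xi(\psi)&=\psi*\nabla^2\psi+\nabla\psi*\nabla\psi+\Rm*\psi*\psi.
\end{align*}
Here $\nabla$ and $\Rm$ belong to $\bar g_\xi$, and $*$ denotes contractions whose coefficients are smooth functions of $\psi$. Define
\begin{equation}\label{calF}
\F(\xi)=-2\Ric'_{b_\xi}(\chi P+T)+2(\Lambda-a)b_\xi+\Lie_{\chi(a-B)y+Y}\,b_\xi.
\end{equation}

\begin{lem}\label{error}
The map $\F$ is smooth into $C^{l,\alpha}_{-\tau}$ for every $l$, and $\F(0)=0$. The error $\E(\xi)$ vanishes outside $\{|x|\le2\}$. As a tensor on $N$,
\[
\E(\xi)=\lambda^2\eta\bigl(\F(\xi)-\dot\xi\cdot\pa_\xi b_\xi\bigr)+\E_1(\xi,t),
\]
where $\E_1$ does not involve $\dot\xi$, and $|\nabla^l\pa_\xi^j\E_1|_b\le C_{l,j}\lambda^3r^{1-\tau-l}$.
\end{lem}
The proof is in Section \ref{s92}. We can now write \eqref{psi} as
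\begin{equation}\label{AQ}
\mathsf A(\psi,\xi)=\mathsf Q(\psi,\xi).
\end{equation}
The linear part is
\begin{align*}
\mathsf A(\psi,\xi)&=\mathsf P\psi+\lambda^2\eta\bigl(\dot\xi\cdot k-\F'(0)\xi\bigr),\\
\mathsf P\psi&=\Lie_\D\psi-\Delta_{L,\bar g_0}\psi-2\Lambda\psi,
\end{align*}
with $\dot\xi\cdot k=\sum\dot\xi_ik_i$. The remainder is
\begin{align*}
\mathsf Q(\psi,\xi)&=\E_1+\lambda^2\eta\bigl(\F(\xi)-\F'(0)\xi-\dot\xi\cdot(\pa_\xi b_\xi-k)\bigr)\\
&\quad+(\Delta_{L,\bar g_\xi}-\Delta_{L,\bar g_0})\psi+\mathcal N_\xi(\psi).
\end{align*}

\subsection{Fixed Point Argument}
Let $\rho=\min\{\lambda r,1\}$ in the inner chart, and $\rho=1$ elsewhere. At the scale $\rho$, the metrics $\bar g_0$ have uniformly bounded geometry. For a tensor $h$ on $M_t$, put
\[
|h|_l(z)=\sum_{i\le l}\rho(z)^i\sup|\nabla^ih|+\rho(z)^{l+\alpha}[\nabla^lh]_\alpha.
\]
The norms on the right are those of $\bar g_0$ on the ball of radius $c\rho(z)$ about $z$, for a small fixed $c$. Let $\|h\|_{\rm ext}$ be the seminorm $\|\cdot\|_*$ of Section \ref{s4}, taken over the complement of $\{|x|<1\}$. For $\delta>0$ define
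\begin{align*}
\|G\|_{\Y_\delta}&=\sup_{t\in I}\lambda^{-\frac n2-1-\delta}\Bigl(\sup_{M_t}\rho^{\frac n2+1}|G|_0+\|G\|_{\rm ext}\Bigr),\\
\|(\psi,\xi)\|_{\X_\delta}&=\sup_{t\in I}\lambda^{-\frac n2-1-\delta}\Bigl(\sup_{M_t}\rho^{\frac n2-1}|\psi|_2+\|\psi\|_{\rm ext}\Bigr)+\sup_{t\in I}\lambda^{-\delta}\bigl(|\xi|+|\dot\xi|\bigr).
\end{align*}
We require $G$, $\psi$, $\nabla\psi$, $\nabla^2\psi$ and $\dot\xi$ to be continuous. These are Banach spaces.

In the inner chart we regard $G$ as a tensor on $N$ and write $\psi=\lambda^2\phi$. Since $\bar g_0$ is comparable to $\lambda^2b$, elements of norm one satisfy
\begin{equation}\label{innernorm}
|G|_b\le C\lambda^{2+\delta}r^{-1-\frac n2},\qquad|\phi|_b\le C\lambda^{2+\delta}r^{1-\frac n2},
\end{equation}
together with the corresponding H\"older bounds. Conversely, these bounds control the weighted suprema in the inner chart. From now on
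\[
\delta=\tfrac18,\qquad\kappa=\tfrac1{40(n+3)}.
\]

\begin{prop}\label{param}
There is a linear map $\mathsf R:\Y_\delta\to\X_{1/10}$ such that
\[
\|\mathsf RG\|_{\X_{1/10}}+\|\mathsf A\mathsf RG-G\|_{\Y_{\delta+\kappa}}\le C\|G\|_{\Y_\delta}.
\]
\end{prop}

\begin{lem}\label{nonlin}
Fix a ball in $\X_{1/10}$, with radius independent of $\lambda_0$. For small $\lambda_0$, the map $\mathsf Q$ is bounded and Lipschitz from this ball into $\Y_{1/5}$, with constants independent of $\lambda_0$.
\end{lem}

Proposition \ref{param} is proved in Sections \ref{s7} and \ref{s8}, and Lemma \ref{nonlin} in Section \ref{s93}. Assuming them, consider the map
\[
G\mapsto(G-\mathsf A\mathsf RG)+\mathsf Q(\mathsf RG)
\]
on the unit ball of $\Y_\delta$. Since $\delta+\kappa<\frac15$, it is bounded and Lipschitz into $\Y_{\delta+\kappa}$, uniformly in $\lambda_0$. The inclusion $\Y_{\delta+\kappa}\subset\Y_\delta$ has norm at most $\lambda_0^\kappa$. Hence, for small $\lambda_0$, the map is a contraction of the unit ball. If $G$ is its fixed point, then $(\psi,\xi)=\mathsf RG$ solves \eqref{AQ}, and
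\begin{equation}\label{final}
|\psi|_2\le C\lambda^{\frac n2+\frac{11}{10}}\rho^{1-\frac n2},\qquad|\xi|+|\dot\xi|\le C\lambda^{\frac1{10}}.
\end{equation}

\section{Analysis of the Inner Solution}\label{s7}
Fix $G$ with $\|G\|_{\Y_\delta}\le1$. Every step below is linear in $G$.

\subsection{Choice of $\xi(t)$}
We regard $\eta G$ as a tensor on $N$, supported in $\{r\le2/\lambda\}$. By \eqref{innernorm},
\[
\|\eta G\|_{C^{0,\alpha}_{-1-n/2}}+|\langle\eta G,k_i\rangle|\le C\lambda^{2+\delta},\qquad\|r\eta G\|_2\le C\lambda^{2+\delta}|\log\lambda|^{1/2}.
\]
Let $\mathsf M_{ij}=\langle\pa_{\xi_j}\F(0),k_i\rangle$. We use Lemma \ref{perron} to solve
\[
\dot\xi_i-(\mathsf M\xi)_i=\lambda^{-2}\langle\eta G,k_i\rangle.
\]
The solution satisfies
\begin{equation}\label{xi}
|\xi|+|\dot\xi|\le C\lambda^{\delta-\kappa}.
\end{equation}
By the choice of $\xi$, the tensor
\[
G^\perp=\eta G-\lambda^2\bigl(\dot\xi\cdot k-\F'(0)\xi\bigr)
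\]
is orthogonal to $\K$ at each time. Since $\tau>\frac n2+1$, we have
\begin{equation}\label{Gperp}
\|G^\perp\|_{C^{0,\alpha}_{-1-n/2}}+\|rG^\perp\|_2\le C\lambda^\gamma,\qquad\gamma=2+\delta-\kappa.
\end{equation}

\subsection{Construction of $\phi(y,t)$}
We add a damping term to the inner equation. It will be returned to the outer problem as an error. Extend $G^\perp$ by zero outside $I$.

\begin{lem}\label{inner}
There is a solution $\phi$, linear in $G^\perp$, of
\begin{equation}\label{inneq}
\lambda^2(\pa_t+8|a|)\phi=L_b\phi+G^\perp\quad\text{on }N\times I,
\end{equation}
whose $C^{2,\alpha}_{1-n/2}$ norm on $\{r\le4/\lambda\}$ is at most $C\lambda^{\gamma-\kappa}$.
\end{lem}
\begin{proof}
Introduce the time $s$ by $ds=\lambda^{-2}dt$, and put
\[
\phi(t)=\int_{-\infty}^te^{-8|a|(t-t')}\,e^{(s(t)-s(t'))L_b}G^\perp(t')\,\lambda(t')^{-2}dt'.
\]
The integral converges in $L^2$, is orthogonal to $\K$, and solves \eqref{inneq}.

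On $\K^\perp$, Lemma \ref{coer} and Hardy's inequality give
\[
\|\nabla h\|_2\le C\|(-L_b)^{1/2}h\|_2,\qquad\|(-L_b)^{-1/2}h\|_2\le C\|rh\|_2.
\]
The second bound follows by duality from $\|h/r\|_2\le C\|(-L_b)^{1/2}h\|_2$. Also $\|h\|_2\le\|rh\|_2$. By the spectral theorem, for $h\perp\K$ and $\sigma>0$,
\[
\|\nabla e^{\sigma L_b}h\|_2\le C\min\{\sigma^{-1/2},\sigma^{-1}\}\|rh\|_2\le C\sigma^{-1+\kappa/2}\|rh\|_2.
\]
Write $v=t-t'\ge0$. Then
\[
s(t)-s(t')\ge v\,\lambda(t)^{-2}e^{-2|a|v},\qquad\lambda(t')^{\pm1}\le\lambda(t)^{\pm1}e^{|a|v}.
\]
Using \eqref{Gperp} and $\gamma\le3$, we obtain for all $t\in\R$
\begin{equation}\label{H1}
\|\phi(t)/r\|_2\le C\|\nabla\phi(t)\|_2\le C\lambda(t)^{\gamma-\kappa}\int_0^\infty v^{-1+\kappa/2}e^{-|a|v}dv\le C\lambda(t)^{\gamma-\kappa}.
\end{equation}

Now let $t\in I$ and $r_0=r(y_0)\le4/\lambda(t)$. Apply Lemma \ref{schauder}, rescaled, on $B(y_0,cr_0)\times(s(t)-c^2r_0^2,s(t)]$, with $c$ small. On this cylinder $t$ varies by at most one, so $\lambda$ varies by a bounded factor. Moreover $r_0^2(|\Rm|+\lambda^2)\le C$ there. The scale-invariant $C^{2,\alpha}$ norm of $\phi(t)$ near $y_0$ is therefore at most
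\[
Cr_0^{-\frac n2}\cdot r_0\lambda^{\gamma-\kappa}+Cr_0^2\cdot r_0^{-1-\frac n2}\lambda^\gamma,
\]
by \eqref{H1} and \eqref{Gperp}. This is the claim.
\end{proof}

Set
\[
\psi_1=\lambda^2\eta\phi,\qquad\nu=\tfrac n2+1+\delta.
\]
By Lemma \ref{inner} and \eqref{xi}, the pair $(\psi_1,\xi)$ is bounded in $\X_{\delta-2\kappa}\subset\X_{1/10}$. As a tensor on $N$,
\[
\mathsf P\psi_1=\lambda^2\pa_t(\eta\phi)-\Delta_{L,\hat g_0}(\eta\phi)+\lambda^2\bigl(2(a-\Lambda)-\Lie_X\bigr)(\eta\phi).
\]
On the support of $\eta$ we have $\hat g_0-b=O((\lambda r)^2)$ and $X=O(r)$, with the corresponding bounds for derivatives. Also $\pa_t\eta=O(1)$, and the derivatives of $\eta$ are supported where $r\sim1/\lambda$. Hence $\mathsf P\psi_1$ differs from $\eta(\lambda^2\pa_t-L_b)\phi$ by terms of the form
\[
O(\lambda^2)\phi+O(\lambda^2r)\nabla\phi+O(\lambda^2r^2)\nabla^2\phi.
\]
The damping term in \eqref{inneq} has the same form. Thus $\mathsf A(\psi_1,\xi)$ equals $\eta^2G$ up to such terms, which are supported in $\{|x|\le2\}$. The tensor $(1-\eta^2)G$ is supported where $\rho=1$. We conclude that
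\begin{equation}\label{G1}
\mathsf A(\psi_1,\xi)=G-G_1,\qquad\rho^{\frac n2-1}|G_1|_0+\|G_1\|_{\rm ext}\le C\lambda^{\nu-2\kappa}.
\end{equation}
So $G_1$ loses the factor $\lambda^{-2\kappa}$ compared with $G$, but gains the factor $\rho^2$.

\section{Analysis of the Outer Solution}\label{s8}
\begin{proof}[Proof of Proposition \ref{param}]
Let $\eta_1=\eta(x/\lambda^{2\kappa})$, extended by $1$ over the bubble. On its support $\rho\le2\lambda^{2\kappa}$, so \eqref{G1} gives
\begin{equation}\label{near}
\|\eta_1G_1\|_{\Y_{\delta+2\kappa}}\le C.
\end{equation}
The tensor $G_2=(1-\eta_1)G_1$ vanishes for $|x|\le\lambda^{2\kappa}$, and we regard it as a tensor on $M_o$. At unit scale,
\[
\|G_2\|_{C^\alpha}+\|G_2\|_*\le C\lambda^{\nu-2\kappa}\lambda^{2\kappa(1-\frac n2-\alpha)}\le C\lambda^{\nu-(n+2)\kappa}.
\]
The last exponent exceeds $\frac n2+1$. Lemma \ref{outer} therefore gives a solution of $\pa_tu-L_ou=G_2$ with
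\begin{equation}\label{u}
\|u\|_{C^{2,\alpha}}+\|u\|_*\le C\lambda^{\nu-(n+3)\kappa}=C\lambda^{\nu-\frac1{40}}.
\end{equation}
Put $\psi_2=\chi u$. Since $\rho\le1$ and $\delta-\frac1{40}=\frac1{10}$, the pair $(\psi_2,0)$ is bounded in $\X_{1/10}$.

For small $\lambda_0$ we have $\chi G_2=G_2$. Consider
\[
G_3:=\mathsf P(\chi u)-\chi(\pa_t|_x-L_o)u=\mathsf P\psi_2-G_2.
\]
It vanishes outside $\{2\lambda\le|x|\le2\}$. It contains no time derivative of $u$, because $\D-\pa_t|_x$ is tangent to the time slices. Where $2\le r\le3$, we have $|G_3|_0\le C\lambda^{-2}\|u\|_{C^{2,\alpha}}$. Where $r\ge3$,
\[
\bar g_0-g_o=O(r^{-\tau}),\qquad\D-\pa_t|_x-\nabla f=-\eta Y=O(\rho r^{-\tau}),
\]
measured with $g_o$, and the same holds for derivatives at the scale $\rho$. In both regions
\[
|G_3|_0\le C\rho^{-2}r^{-\tau}\|u\|_{C^{2,\alpha}}\le C\lambda^{\frac n2-1}\lambda^{\nu-\frac1{40}}\rho^{-\frac n2-1}.
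\]
Since $n\ge4$, this bounds $G_3$ in $\Y_{\delta+1/2}$.

Define $\mathsf RG=(\psi_1+\psi_2,\xi)$. Then
\[
\mathsf A\mathsf RG-G=-G_1+G_2+G_3=-\eta_1G_1+G_3.
\]
This is bounded in $\Y_{\delta+\kappa}$ by \eqref{near}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t4}]
Let $(\psi,\xi)$ be the solution found in Section \ref{s6}. By \eqref{final}, $|\psi|_2\le C\lambda^{2+1/10}$ everywhere. So $g=\bar g_\xi+\psi$ is a complete metric and solves \eqref{RDT}.

At the scale $\rho$, equation \eqref{psi} is uniformly parabolic, after the drift has been removed as in Lemma \ref{outer}. Its source $\E(\xi)$ is bounded in $\Y_{1/10}$, together with all its scale-invariant spatial derivatives. We differentiate the equation in space and apply Lemma \ref{schauder} repeatedly. This shows that the first bound in \eqref{final} holds for $|\psi|_l$, for every $l$. In the immortal case we discard the first unit of time for this step.

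The field $W$ is now smooth in space, and its derivatives are continuous and bounded on compact time intervals. The field $\nabla f$ grows at most linearly. Hence $\D-W$ has a global flow. The pullback of $g$ by this flow solves \eqref{RF} and is smooth in space. By the equation, it is also smooth in time.

For fixed $\varrho>0$, \eqref{ansatz} and \eqref{final} show that $g-g_o=O(\lambda^{n/2+1})$ outside $\{|x|\le\varrho\}$, with all derivatives. The remaining region has diameter at most $C\varrho$ for small $\lambda$. This proves (c1). On each compact subset of $N$ we have $\lambda^{-2}g-b=O(\lambda^{1/10})$, with all derivatives. This proves (c2).

Finally, $\hat g_\xi-b_\xi=O((\lambda r)^2)$ with derivatives, and $\rho^{-2}|\psi|_2\le C\lambda^{1/10}$. Since $b_\xi$ is Ricci-flat, it follows that $|\Ric(g)|\le C$. Also $|\Rm(g)|\le C+C\lambda^{-2}r^{-\tau-2}$ in the inner chart, and $|\Rm(g)|\le C$ elsewhere. Together with (c2), this proves (c3).
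\end{proof}

\section{Appendix}
\subsection{Proof of Lemma \ref{decay}}\label{s91}
We first show the following. Let $h$ be a decaying $\Gamma$-invariant tensor on $\R^n\setminus B_2$ such that
\begin{equation}\label{hyp}
\Delta_{g_e}h=O_\infty(r^{-\tau-2}),\qquad\beta_{g_e}(h)=O(r^{-\tau-1}).
\end{equation}
Then $h=O_\infty(r^{-\tau})$.

Since $\tau$ is not an integer, $\Delta_{g_e}$ has a bounded right inverse from weight $-\tau-2$ to weight $-\tau$ \cite{Ba}. Subtracting its value on $\Delta_{g_e}h$ leaves a decaying harmonic tensor. Thus
\[
h_{ij}=A_{ij}r^{2-n}+A_{ijl}\pa_lr^{2-n}+O_\infty(r^{-\tau}),
\]
where we retain only terms that decay more slowly than $r^{-\tau}$. Each retained term is $\Gamma$-invariant and is annihilated by $\beta_{g_e}$.

Replace $h$ by $h-\frac12(\tr h)g_e$. This substitution is invertible and turns $\beta_{g_e}$ into the divergence. The condition on the first term gives $A_{ij}=0$. The condition on the second gives $A_{ijl}+A_{lji}=2\delta_{il}v_j$ for a vector $v$. This vector is $\Gamma$-invariant, so it vanishes. A tensor which is symmetric in $(i,j)$ and antisymmetric in $(i,l)$ is zero. This proves the claim. The argument also bounds the $C^{l,\alpha}_{-\tau}$ norm of $h$ by the $C^{l-2,\alpha}_{-\tau-2}$ norm of $\Delta_{g_e}h$ and a local norm of $h$.

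(i) On a Ricci-flat manifold, $\tr h$ and $\operatorname{div}h$ lie in the kernel of the rough Laplacian. They decay, so they vanish by the maximum principle. Since $b-g_e=O_\infty(r^{-\tau})$, the conditions \eqref{hyp} hold. Conversely, $L^2$ solutions decay by local elliptic estimates.

(ii) Let $\sigma=n-\frac94$, so that $\sigma<n-2$ and $2\sigma>\tau$. By \cite[Section 2]{DK}, the stationary points near $b$ are Ricci-flat, have zero DeTurck field, and differ from $b$ by $O_\infty(r^{1-n})$. They lie in the manifold produced by the implicit function theorem in $C^{l,\alpha}_{-\sigma}$, on which $L_b$ is Fredholm with kernel $\K$. By integrability they fill this manifold. So $h_\xi=b_\xi-b$ is smooth in $\xi$ with values in $C^{l,\alpha}_{-\sigma}$.

The stationary equation expresses $\Delta_{g_e}h_\xi$ through terms quadratic in $h_\xi$ and terms with a factor $b-g_e$ or one of its derivatives. Hence $\Delta_{g_e}h_\xi$ is smooth in $\xi$ with values in $C^{l-2,\alpha}_{-\tau-2}$. In the same way, the vanishing of the DeTurck field gives the second condition in \eqref{hyp}, also after differentiating in $\xi$. The claim and its bound now give (ii). \qed

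\subsection{Proof of Lemma \ref{error}}\label{s92}
By \eqref{linric} and the choice of $Y$, we have $\F(0)=F_*+L_bT=0$. Put $e_\xi=b_\xi-g_e$. For $r\ge3$, \eqref{jet} and \eqref{calF} give
\begin{equation}\label{Fend}
\begin{split}
\F(\xi)={}&-2(\Ric'_{b_\xi}-\Ric'_{g_e})(P)-2\Ric'_{b_\xi}(T)\\
&+2(\Lambda-a)e_\xi+\Lie_{(a-B)y}e_\xi+\Lie_Yb_\xi.
\end{split}
\end{equation}
Each term is smooth in $\xi$ with values in $C^{l,\alpha}_{-\tau}$.

Outside $\{|x|\le2\}$, the error vanishes by \eqref{sol}. In the inner chart,
\[
\E(\xi)=-2\Ric(\hat g_\xi)+\lambda^2\bigl(2(\Lambda-a)\hat g_\xi+\Lie_X\hat g_\xi-\pa_t\hat g_\xi\bigr).
\]
The only term containing $\dot\xi$ is $-\lambda^2\eta\,\dot\xi\cdot\pa_\xi b_\xi$. So we may assume $\dot\xi=0$. All estimates below also hold for derivatives in $\xi$, and each spatial derivative gains a factor $r^{-1}$.

(i) Region $r\le3$. Here $\hat g_\xi=b_\xi+\lambda^2(\chi P+T)+O(\lambda^3)$, $\pa_t\hat g_\xi=O(\lambda^2)$, and $X=\chi(a-B)y+Y+O(\lambda)$. Taylor expansion gives $\E=\lambda^2\F(\xi)+O(\lambda^3)$.

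(ii) Region $3\le r\le1/\lambda$. Put $w=e_\xi+\lambda^2T$, so that $\hat g_\xi=g_e+\theta_\lambda+w$. The metric $g_e+\theta_\lambda$, with the vector field $ay-\nabla f$, has zero error. Subtracting this identity, we get
\begin{align*}
\E={}&-2\bigl(\Ric(b_\xi+\theta_\lambda+\lambda^2T)-\Ric(g_e+\theta_\lambda)\bigr)\\
&+\lambda^2\bigl(2(\Lambda-a)w+\Lie_{ay-\nabla f}w-\pa_tw+\Lie_Y\hat g_\xi\bigr).
\end{align*}
We have
\[
\theta_\lambda=\lambda^2P+O((\lambda r)^3),\qquad\nabla f=By+O(\lambda r^2),\qquad\lambda^2T=O((\lambda r)^2r^{-\tau}).
\]
The difference $\Ric(b_\xi+\theta_\lambda)-\Ric(g_e+\theta_\lambda)$ vanishes if $e_\xi=0$. It also vanishes if $\theta_\lambda=0$, since $b_\xi$ is Ricci-flat. Expanding in $\theta_\lambda$, it equals
\[
\lambda^2(\Ric'_{b_\xi}-\Ric'_{g_e})(P)+O\bigl(r^{-\tau-2}(\lambda r)^3\bigr).
\]
Adding $\lambda^2T$ to the metric changes the Ricci tensor by $\lambda^2\Ric'_{b_\xi}(T)+O(\lambda^4r^{2-\tau})$. The second line in the formula for $\E$ equals $\lambda^2$ times the second line of \eqref{Fend}, up to $O(\lambda^3r^{1-\tau})$. Since $\lambda r\le1$, we obtain $\E=\lambda^2\F(\xi)+O(\lambda^3r^{1-\tau})$.

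(iii) Region $1\le|x|\le2$. Measured with $g_o$, both $\bar g_\xi-g_o$ and $\eta Y$ are $O(\lambda^\tau)$, with their derivatives in space and time. Hence $|\E|_b\le C\lambda^{2+\tau}$. The same bound holds for $\lambda^2\eta\F(\xi)$. In this region $\lambda^{2+\tau}$ is comparable to $\lambda^3r^{1-\tau}$. \qed

\subsection{Proof of Lemma \ref{nonlin}}\label{s93}
We estimate the four terms of $\mathsf Q$. The first three are supported in $\{|x|\le2\}$, so their exterior seminorms are controlled by pointwise bounds.

Since $r\le2/\lambda$, Lemma \ref{error} gives
\[
|\E_1|_b\le C\lambda^3r^{\frac34}r^{-1-\frac n2}\le C\lambda^{2+\frac14}r^{-1-\frac n2}.
\]
By \eqref{innernorm}, $\E_1$ is bounded in $\Y_{1/4}$.

The second term is at most $C\lambda^2(|\xi|+|\dot\xi|)|\xi|r^{-\tau}$ in the norm of $b$. It is therefore bounded in $\Y_{1/5}$.

Since $|\bar g_\xi-\bar g_0|_2\le C|\xi|$, the third term is at most $C|\xi|\rho^{-2}|\psi|_2$. It is also bounded in $\Y_{1/5}$.

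For the last term, $|\mathcal N_\xi(\psi)|_0\le C\rho^{-2}|\psi|_2^2$ and $|\psi|_2\le C\lambda^2$. This gives the required pointwise bound. Under (O1) we also need the weighted $L^2$ bound. On unit balls $U$, the Gagliardo--Nirenberg inequality gives
\[
\|\nabla\psi\|_{L^4(U)}^2\le C\|\psi\|_{L^2(U)}\|\psi\|_{C^2(U)}.
\]
Since $|\nabla f|$ is bounded, the weight $e^{-f}$ is comparable to a constant on each such ball. Squaring and summing over a uniformly locally finite cover, we obtain
\[
\|\mathcal N_\xi(\psi)\|_{\rm ext}\le C\lambda^{n+2}\|(\psi,\xi)\|^2_{\X_{1/10}}.
\]
This is more than is required.

The Lipschitz bounds follow from the same estimates applied to the differential of $\mathsf Q$. Indeed, $\E_1$ obeys the same bound after differentiation in $\xi$. The differential of each other term is a product of the same type, with one factor replaced by the variation $(\psi',\xi')$ or with an extra factor from it. For the product $\nabla\psi*\nabla\psi'$ in the weighted $L^2$ norm, we apply H\"older's inequality and then the $L^4$ bound to each factor. \qed

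\end{document}
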